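\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cD}{{\mathcal D}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Graphs with nonvanishing mean Levi curvature]{Smoothness of Lipschitz graphs with nonvanishing mean Levi curvature in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the prescribed mean Levi curvature equation for graphs in $\C^{n+1}$. It is a degenerate elliptic equation in nondivergence form, whose vector fields depend on the gradient of the solution. We prove for every $n$ that locally Lipschitz viscosity solutions are $C^\infty$ when the curvature is smooth and does not vanish. To our knowledge this was known only for $n=1$. A ring barrier first gives the continuity of the complex tangent plane. A weighted maximum principle then bounds the Euclidean Hessian from one side, so that the equation controls the horizontal Hessian. Anisotropic dilations and a Liouville property give the remaining second derivatives.
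\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We write the points of $\R^{2n+1}$ as $x=(z,t)$, with $z=(z_1,\dots,z_{2n})\in\R^{2n}=\C^n$, and we denote by $J$ the multiplication by $i$. For $q=(q_z,q_t)\in\R^{2n+1}$ let $a(q)\in\R^{2n}$ be the solution of
\begin{equation}\label{CR}
q_z+q_t\,a=Ja.
\end{equation}
A function $u$ determines $2n$ vector fields and a horizontal Hessian,
\[
X_j=\p_{z_j}+a_j(Du)\,\p_t,\qquad H_{ij}=D^2u(X_i,X_j),
\]
where $D^2u$ is the Euclidean Hessian. Our equation is
\begin{equation}\label{levi}
\tr\big(g(a)H\big)=k(x,u)\sqrt{1+|Du|^2},\qquad g(a)=I-\frac{a\otimes a+Ja\otimes Ja}{1+|a|^2}.
\end{equation}

Place the graph of $u$ in $\C^{n+1}$, with last coordinate $t+iu$. The vectors $(X_j,X_ju)$ span its complex tangent hyperplane, and $g$ is the inverse of their Gram matrix. Thus \eqref{levi} says that the second fundamental form has trace $k$ on that hyperplane. Up to a dimensional factor, this trace is the mean Levi curvature.

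\begin{definition}
A continuous function $u$ is a viscosity subsolution (supersolution) of \eqref{levi} if the following holds. Whenever a $C^2$ function $\varphi$ touches $u$ from above (below) at a point, $\varphi$ satisfies \eqref{levi} at that point with $\ge$ (with $\le$). A viscosity solution is both a subsolution and a supersolution.
\end{definition}

Lipschitz solutions of the Dirichlet problem were constructed by Slodkowski and Tomassini \cite{ST} for $n=1$, and by Martino and Montanari \cite{MM} in higher dimension. For $n=1$ and $k\neq0$, Citti, Lanconelli and Montanari \cite{CLM} proved that such solutions are smooth. For $n\geq2$, the smoothness results for Levi type equations in \cite{CM}, \cite{ML} start from a classical solution. Moreover, the Levi Monge--Amp\`ere equation has nonsmooth Lipschitz solutions with smooth curvature \cite{GLM}. Regularity in higher dimension is recalled as an open problem in the introduction of \cite{M}, and we know of no later solution for \eqref{levi}.

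Here we settle the problem for the mean Levi curvature. We prove that
\begin{quote}
\emph{for every $n\geq1$, if $k$ is smooth and nowhere zero, then every locally Lipschitz viscosity solution of \eqref{levi} is of class $C^\infty$}
\end{quote}
(Theorem \ref{main}). We also obtain interior estimates for all derivatives in terms of $k$ and of the Lipschitz constant (Theorem \ref{interior}). We assume neither pseudoconvexity nor smallness of the gradient.

If nothing depends on $t$, then \eqref{levi} is uniformly elliptic and the result is classical. In general one direction is missing, and the fields $X_j$ have only bounded measurable coefficients. The pointwise estimates in \cite{M}, \cite{GuM}, \cite{AGT}, and the recent kinetic ones in \cite{HZ}, \cite{LMM}, concern fixed smooth vector fields, so they do not apply.

One step of our argument resembles the idea behind Montanari's weighted Aleksandrov--Bakelman--Pucci (ABP) estimate in the Grushin plane \cite{M}. On the contact set the Euclidean Hessian has a sign. There the equation, which prescribes only a trace, controls the whole horizontal Hessian, and the return to the Euclidean Hessian costs one scalar weight. In \cite{M} this is combined with barriers on rings and with anisotropic dilations.

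We also use barriers and dilations, and we show that every point is a contact point, in the sense that $D^2u\leq CI$ (Theorem \ref{semi}). To do so we compare $D^2u$ with a weighted quadratic form, for which the cubic terms of the twice differentiated equation cancel to leading order. What remains is a positive quadratic term, due to $k>0$ and to the strict convexity of $\sqrt{1+|q|^2}$. After this the equation bounds $H$, and all of $D^2u$ is controlled by the single weight $1+|u_{tt}|$. This weight fixes the scale of a dilation, and a Liouville property shows that it is bounded.

Several other ideas are borrowed.
\begin{itemize}
\item The fields $X_j$, and the fact that the derivatives of $a$ are horizontal derivatives of $Du$, are basic in \cite{CLM}.
\item Weighting a curvature by a function of the gradient is the method of Ecker and Huisken \cite{EH}. The operator on the tangent bundle in Section \ref{sweight} is in the spirit of Krylov's quasiderivatives \cite{K}.
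\item The gradient image is studied through its extreme points, as in De Silva and Savin \cite{DS}.
\item Horizontal and vertical gradients are combined in Section \ref{shigher} as in Baudoin and Garofalo \cite{BG}.
\end{itemize}

Section \ref{sprel} collects identities and changes of variables. Section \ref{sbarrier} contains the ring barrier and the continuity of $a(Du)$. The one-sided bound is proved in Section \ref{sweight}, and Section \ref{shigher} passes from second to higher derivatives. In Section \ref{sliouville} we complete the estimates for smooth solutions. Section \ref{sviscosity} transfers them to viscosity solutions, by viewing an elliptic regularization of \eqref{levi} as the same equation in one more complex variable.

\section{The horizontal Hessian and dilations}\label{sprel}

We denote Euclidean balls by $B_r$. We write $Xf=(X_jf)_j$ and, for a constant vector $e=(e_z,e_t)$, $u_e=\p_eu=Du\cdot e$. We abbreviate $a(Du)$ to $a$ and put
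\[
R=(J-u_t)^{-1}=-\frac{J+u_t}{1+u_t^2}.
\]
By \eqref{CR}, $Xu=Ja$ and $1+|Du|^2=(1+u_t^2)(1+|a|^2)$.

Changes of variables lead to the slightly more general equation
\begin{equation}\label{gen}
\tr\big(g(a)H\big)=b(x,u,Du).
\end{equation}
Here $b=b(x,s,q)$ is smooth, and $g(a)$ is any smooth positive definite symmetric matrix commuting with $J$. Set $\sigma=g^{1/2}$ and $Y_\alpha=\sum_j\sigma_{\alpha j}X_j$. The vectors $Y_\alpha$ are functions of $a$, and the left side of \eqref{gen} is $\sum_\alpha D^2u(Y_\alpha,Y_\alpha)$.

\begin{lemma}\label{ident}
For a smooth function $u$ and a constant vector $e$,
\begin{equation}\label{da}
\p_ea=R\,Xu_e,\qquad \p_e^2a=R\,(Xu_{ee}+2u_{et}\,\p_ea).
\end{equation}
Moreover $[X_i,X_j]=\Omega_{ji}\p_t$, where the matrix $\Omega$ satisfies
\begin{equation}\label{bracket}
(1+u_t^2)\tr(gJ\Omega)=2\tr(gH).
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $D_zu+u_ta=Ja$ once and twice gives \eqref{da}. In particular $X_ia_j=(RH)_{ji}$. Hence $\Omega=RH-(RH)^T=-(JH+HJ)/(1+u_t^2)$, and \eqref{bracket} follows because $gJ=Jg$.
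\end{proof}

Thus, where $b\ne0$, the fields $X_j$ and their commutators span $\R^{2n+1}$. By the computation that gives \eqref{da}, a variation $f$ of $u$ produces the variation $R\,Xf$ of $a$. The linearization of \eqref{gen}, without its zero order term, is therefore
\[
\cL f=\sum_\alpha D^2f(Y_\alpha,Y_\alpha)+\theta\cdot Yf-b_q\cdot Df,
\]
where $\theta\in\R^{2n}$ is defined by
\begin{equation}\label{theta}
\theta\cdot\xi=2\sum_\alpha D^2u\big(Y_\alpha,\ \p_aY_\alpha[R\sigma^{-1}\xi]\big).
\end{equation}
The vector $\theta$ is linear in $XDu$, with coefficients that are smooth functions of $Du$. We have
\begin{equation}\label{lin}
\cL u_e=b_x\cdot e+b_su_e,\qquad \cL(f_1f_2)=f_1\cL f_2+f_2\cL f_1+2\,Yf_1\cdot Yf_2 .
\end{equation}

\begin{lemma}[Dilations]\label{dil}
Let $u$ solve \eqref{gen} near $x_0$, and let $\rho,h>0$. Put $a_0=a(Du(x_0))$, $\sigma_0=\sigma(a_0)$, $T=\rho\sigma_0$ and
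\[
\tilde u(z,t)=\frac1h\Big(u\big(x_0+(Tz,\ ht+a_0\cdot Tz)\big)-u(x_0)-Ja_0\cdot Tz\Big).
\]
Then, at corresponding points,
\[
\tilde u_t=u_t,\quad \tilde a=\frac{T(a-a_0)}h,\quad \tilde H=\frac{THT}h,\quad \tilde X\tilde u_t=TXu_t,\quad \tilde u_{tt}=hu_{tt}.
\]
The function $\tilde u$ solves \eqref{gen} with
\[
\tilde g(\tilde a)=\sigma_0^{-1}\,g\big(a_0+h\rho^{-1}\sigma_0^{-1}\tilde a\big)\,\sigma_0^{-1},\qquad \tilde b=\rho^2h^{-1}b .
\]
\end{lemma}

\begin{proof}
We have $D_z\tilde u=h^{-1}T(D_zu+u_ta_0-Ja_0)=(J-u_t)h^{-1}T(a-a_0)$, which gives $\tilde a$. The linear part of the change of variables then maps $\tilde X_j$ to $\sum_iT_{ij}X_i$ and $\p_t$ to $h\p_t$. The other formulas follow.
\end{proof}

\begin{definition}
Fix $L\geq1$. An admissible solution is a solution $u\in C^\infty(B_1)$ of \eqref{levi} such that $u(0)=0$ and $|Du|\leq L$, where $k$ is smooth on $\overline B_1\times[-L,L]$ with $k\geq1/L$ and $\|k\|_{C^3}\leq L$. A constant is universal if it depends only on $n$ and $L$.
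\end{definition}

\section{Barriers and continuity of the complex tangent plane}\label{sbarrier}

We first show that an extreme value of the gradient forces a complex hyperplane into the graph of a blow-up limit.

\begin{lemma}[Ring Barrier]\label{ring}
Let $v_j$ be smooth solutions of \eqref{levi} in balls $B_{r_j}$, $r_j\to\infty$, whose curvatures satisfy $\|k_j\|_{C^1}\to0$. Assume that $v_j(0)=0$, $|Dv_j|\le L$, and $v_j\to v$ locally uniformly. Let $\xi,p\in\R^{2n+1}$ and $x_j\to0$ be such that
\[
Dv_j(x_j)\to\xi,\qquad \limsup_{j\to\infty}\ \sup_{B_{r_j}}|Dv_j-p|\leq|\xi-p| .
\]
Then, with $a_0=a(\xi)$, we have $v(z,a_0\cdot z)=Ja_0\cdot z$ for all $z\in\R^{2n}$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails at $z_0$. Then $z_0\neq0$. Put
\[
d_j^2=(t-a_0\cdot z)^2+(v_j-Ja_0\cdot z)^2 .
\]
There is $\rho\in(0,|z_0|)$ such that, for large $j$, $d_j$ is bounded below by a fixed positive number on $\{|z-z_0|\leq\rho\}$. Consider the ring
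\[
\mathcal R=\{\rho\leq|z-z_0|\leq2|z_0|,\ |t-a_0\cdot z|\leq1\}
\]
and the barrier
\[
\Psi_j=\varphi(z)-\Lambda d_j^2,\qquad \varphi(z)=|z-z_0|^{-\gamma}-(2|z_0|)^{-\gamma},\qquad \gamma=2n(1+L^2).
\]
Since $(1+L^2)^{-1}I\leq g\leq I$, we have $\tr(gD^2\varphi)\geq c_0>0$ in $\mathcal R$. Fix $\Lambda$ so that $\Psi_j\leq0$ on $\p\mathcal R$ for large $j$. Note that $\Psi_j(x_j)\to\varphi(0)>0$.

Now let
\[
Q_j=|Dv_j-\xi|^2+2\big(|\xi-p|^2-|Dv_j-p|^2\big).
\]
Then $Q_j\geq|Dv_j-\xi|^2-o(1)$ and $Q_j(x_j)\to0$. By \eqref{lin},
\[
\cL Q_j=-2|YDv_j|^2+o(1).
\]
Fix $\delta>0$. For large $j$, the function $Q_j-\delta\Psi_j$ has a negative minimum at an interior point of $\mathcal R$. There $|Dv_j-\xi|^2\leq C\delta+o(1)$, with $C$ independent of $\delta$ and $j$. We have
\[
X(t-a_0\cdot z)=a-a_0,\qquad X(v_j-Ja_0\cdot z)=J(a-a_0),
\]
and $\sum_\alpha D^2v_j(Y_\alpha,Y_\alpha)=o(1)$. Hence at the minimum point
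\[
\cL\Psi_j\geq c_0-C\delta-C|YDv_j|-o(1).
\]
It follows that
\[
\begin{split}
0\leq\cL(Q_j-\delta\Psi_j)&\leq-2|YDv_j|^2+C\delta|YDv_j|-c_0\delta+C\delta^2+o(1)\\
&\leq-c_0\delta+C'\delta^2+o(1).
\end{split}
\]
This is false if $\delta$ is small and $j$ is large.
\end{proof}

\begin{theorem}\label{cont}
For every $\eta>0$ there is $r=r(n,L,\eta)>0$ such that every admissible solution satisfies
\[
|a(Du(x))-a(Du(x_0))|\leq\eta\qquad\text{for }x_0\in B_{3/4},\ |x-x_0|\leq r .
\]
\end{theorem}

\begin{proof}
Otherwise, after translations, there are solutions $u_j$ in $B_{1/4}$, with $u_j(0)=0$, such that $a(Du_j)$ oscillates by more than $\eta$ on the closed ball of radius $j^{-j-1}$. The function
\[
\omega_j(r)=\int_{|e|=1}\ \sup_{B_r}\,(Du_j\cdot e)\,de
\]
is nondecreasing and uniformly bounded. So for some $i\in\{1,\dots,j\}$ we have $\omega_j(j^{-i})-\omega_j(j^{-i-1})\leq C/j$. Set $\lambda_j=j^{-i-1/2}$ and $v_j(x)=u_j(\lambda_jx)/\lambda_j$. These functions solve \eqref{levi} with curvatures tending to $0$ in $C^1$.

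Along a subsequence, $v_j\to v$ locally uniformly, and the sets $Dv_j(\overline B_{1/\sqrt j})$ and $Dv_j(\overline B_{\sqrt j})$ converge in the Hausdorff distance to compact sets $K_0\subset K_1$. The support functions of $K_0$ and $K_1$ are ordered and have the same integral. Hence the two sets have the same convex hull $K$.

Call $\xi\in K$ a farthest point if it maximizes on $K$ the distance from some point $p$. Such a point is extreme, so it belongs to $K_0$, and Lemma \ref{ring} applies to it. Let $\xi_0,\xi_1$ be farthest points, and let $a_0=a(\xi_0)$, $a_1=a(\xi_1)$. For $z=J(a_0-a_1)$ we have $a_0\cdot z=a_1\cdot z$. Lemma \ref{ring} then gives $Ja_0\cdot z=Ja_1\cdot z$, that is $a_0=a_1$.

So all farthest points lie in the set $\ell=\{q:a(q)=a_0\}$, which by \eqref{CR} is a straight line. We claim that $K\subset\ell$. Suppose $q\in K\setminus\ell$, and let $q'$ be its projection on $\ell$. For large $s$, the point $q$ is farther from $p=q'-s(q-q')$ than every point of $K\cap\ell$, which is impossible.

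Therefore $a(Dv_j)\to a_0$ uniformly on $\overline B_{1/\sqrt j}$. This contradicts the choice of $u_j$.
\end{proof}

\section{The Hessian with a weight}\label{sweight}

The following estimate is the main step of the paper.

\begin{theorem}[One-sided Bound]\label{semi}
There is a universal $C$ such that every admissible solution satisfies $D^2u\leq CI$ in $B_{3/4}$.
\end{theorem}

\begin{proof}
Fix $x_0\in B_{3/4}$ and a small $\delta\in(0,1)$. In this proof $c$, $C$ and the constants in $O(\cdot)$ are universal and independent of $\delta$. The positive constants $c_1$, $C_1$ may also depend on $\delta$.

\smallskip\noindent
I STEP. \emph{Normalization and choice of the weight.}
Apply Lemma \ref{dil} with $\rho=1$ and with $h$ small, depending on $\delta$. Then apply Theorem \ref{cont} with $\eta=h\delta^2/2$. We obtain a solution of \eqref{gen} in a ball $\overline B_r$, $r=r(n,L,\delta)$, which we still call $u$, such that
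\begin{equation}\label{small}
|u_t|\leq L,\qquad |a|+|\sigma-I|+|\p_a\sigma|+|\p_a^2\sigma|\leq\delta^2 .
\end{equation}
The old gradient is an invertible affine function of the new one. Since $k\geq1/L$ and $\sqrt{1+|q|^2}$ has positive definite Hessian, along the solution we have
\begin{equation}\label{convex}
b_{qq}\geq c_1I,
\end{equation}
and the derivatives of $b$ up to order two are bounded by $C_1$. It suffices to prove $D^2u(0)\leq C_1I$.

For $(x,e)\in\overline B_r\times\R^{2n+1}$ define
\[
\Pi=D^2u(e,e),\qquad N=\delta^{-2}|e_z|^2+e_t^2+u_e^2,\qquad \phi=2L^2+2-|Du|^2 .
\]
By \eqref{small}, $1\le\phi\le C$. Let $\chi$ be the square of a cutoff function supported in $B_r$, with $0\le\chi\le1$ and $\chi(0)=1$. Let $m$ be the maximum of $\chi\Pi/(\phi N)$ over $e\neq0$. We must bound $m$, so assume $m>0$.

The maximum is attained at a point $(\bar x,e)$ with $N=1$ and $\chi(\bar x)>0$. With $\lambda=m/\chi$, the function $\Pi-\lambda\phi N$ has a local maximum, equal to zero, at this point. From now on everything is evaluated there. We have $|e|\leq1$ and $|e_z|\leq\delta$. From $\Pi=\lambda\phi$, and from the vanishing of the derivative in $e$,
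\begin{equation}\label{eigen}
\lambda\leq|Du_e|\leq C\lambda/\delta .
\end{equation}
Put $\beta=Xu_t$, $\mu=\p_ea$ and $\cD=|XDu|$. By \eqref{da} and \eqref{eigen},
\begin{equation}\label{mu}
\begin{gathered}
(J-u_t)\mu=Xu_e=e_t\beta+O(\delta\cD),\qquad u_e=u_te_t+O(\delta),\\
|\mu|\leq C\min\{\cD,\lambda/\delta\}.
\end{gathered}
\end{equation}

\smallskip\noindent
II STEP. \emph{The equation for $\Pi$.}
Let $Y_\alpha'$ and $Y_\alpha''$ be the first and second derivatives of the field $Y_\alpha$ in the direction $e$. By \eqref{small},
\begin{equation}\label{Yprime}
Y_\alpha'=(\sigma\mu)_\alpha\p_t+\sum_jO(\delta^2|\mu|)X_j,\qquad
Y_\alpha''=\p_aY_\alpha[\p_e^2a]+O(\delta^2|\mu|^2).
\end{equation}
Denote by $\nabla_\alpha$ and $\nabla_\alpha^2$ the first and second derivatives at $s=0$ along the straight line $s\mapsto(\bar x+sY_\alpha,\ e+sY_\alpha')$. Set
\[
\cP=\sum_\alpha\nabla_\alpha^2+\theta\cdot\nabla-b_q\cdot D_x .
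\]
On functions of $x$ alone $\cP$ coincides with $\cL$, and it obeys the product rule in \eqref{lin} with $\nabla$ in place of $Y$. At our maximum point,
\begin{equation}\label{max}
\cP\Pi\leq\cP(\lambda\phi N).
\end{equation}

Let $\p_eb$ and $\p_e^2b$ denote total derivatives of $b(x,u,Du)$. Since
\[
\nabla_\alpha^2\Pi=D^4u(Y_\alpha,Y_\alpha,e,e)+4D^3u(Y_\alpha,Y_\alpha',e)+2D^2u(Y_\alpha',Y_\alpha'),
\]
differentiating \eqref{gen} twice gives
\begin{equation}\label{twice}
\sum_\alpha\nabla_\alpha^2\Pi+2\sum_\alpha D^2u(Y_\alpha,Y_\alpha'')=\p_e^2b .
\end{equation}
Next, $\nabla_\alpha\Pi=Y_\alpha u_{ee}+2D^2u(e,Y_\alpha')$ and $D^2u(e,X_j)=O(|\mu|)$. So \eqref{Yprime} yields
\[
\nabla\Pi=\sigma(Xu_{ee}+2u_{et}\mu)+O(\delta^2|\mu|^2).
\]
Comparing with \eqref{da}, we find $\p_e^2a=R\sigma^{-1}\nabla\Pi+O(\delta^2|\mu|^2)$. By \eqref{theta} and \eqref{Yprime}, the second sum in \eqref{twice}, with its factor $2$, is therefore $\theta\cdot\nabla\Pi+O(\delta^2|\mu|^2\cD)$. By \eqref{mu} this error is $O(\delta\lambda\cD^2)$. Finally, \eqref{convex} and \eqref{eigen} give
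\[
\p_e^2b-b_q\cdot Du_{ee}\geq c_1|Du_e|^2-C_1(1+|Du_e|)\geq\tfrac12c_1\lambda^2-C_1' .
\]
Renaming the constants, we have proved
\begin{equation}\label{PPi}
\cP\Pi\geq c_1\lambda^2-C_1-C\delta\lambda\cD^2 .
\end{equation}

\smallskip\noindent
III STEP. \emph{The equation for the weight.}
By \eqref{small}, \eqref{mu} and \eqref{Yprime},
\[
\nabla e_z=O(\delta^2\cD),\qquad \nabla e_t=\mu+O(\delta^2\cD),
\]
\[
\nabla u_e=(J-u_t)\mu+u_t\mu+O(\delta^2\cD)=J\mu+O(\delta^2\cD).
\]
Moreover $\nabla_\alpha^2e=0$, and the once differentiated equation reads $\sum_\alpha\nabla_\alpha^2u_e=\p_eb$. Hence
\begin{equation}\label{plus}
\sum_\alpha\nabla_\alpha^2N-b_q\cdot D_xN\leq4|\mu|^2+C\delta\cD^2+C_1 .
\end{equation}
Using \eqref{mu} and the identity $1+u_tJ=-J(J-u_t)$, we get
\begin{equation}\label{gradN}
\begin{split}
\nabla N&=2(e_t\mu+u_eJ\mu)+O(\delta\cD)\\
&=-2e_tJ(J-u_t)\mu+O(\delta\cD)=-2e_t^2J\beta+O(\delta\cD).
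\end{split}
\end{equation}
By \eqref{theta} and \eqref{small}, $\theta\cdot\xi=2\beta\cdot R\xi+O(\delta^2\cD|\xi|)$. Since $R$ commutes with $J$, the middle expression in \eqref{gradN} and \eqref{mu} give
\[
\begin{split}
\theta\cdot\nabla N&=-4e_t\beta\cdot J\mu+O(\delta\cD^2)\\
&=-4(J-u_t)\mu\cdot J\mu+O(\delta\cD^2)=-4|\mu|^2+O(\delta\cD^2).
\end{split}
\]
This cancels the leading term of \eqref{plus}, and so
\[
\cP N\leq C\delta\cD^2+C_1 .
\]

For the factor $\phi$, \eqref{lin} gives $\cP\phi\leq-c\cD^2+C_1$. Since $|D_zu|\leq C\delta^2$, we also have $\nabla\phi=-2u_t\beta+O(\delta^2\cD)$. As $\beta\cdot J\beta=0$, it follows from \eqref{gradN} that $\nabla\phi\cdot\nabla N=O(\delta\cD^2)$. Altogether,
\begin{equation}\label{PN}
\cP(\phi N)\leq-(c-C\delta)\cD^2+C_1,\qquad|\nabla(\phi N)|\leq C\cD .
\end{equation}

\smallskip\noindent
IV STEP. \emph{Conclusion.}
We have $|D\lambda|\leq C_1\lambda\chi^{-1/2}$, $|D^2\lambda|\leq C_1\lambda\chi^{-1}$ and $|\theta|\leq C\cD$. Thus \eqref{max}, \eqref{PPi} and \eqref{PN} give
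\[
c_1\lambda^2+(c-C\delta)\lambda\cD^2\leq C_1\big(1+\lambda\chi^{-1}+\lambda\chi^{-1/2}\cD\big).
\]
Fix $\delta$ with $C\delta\leq c/2$, and absorb the last term by Young's inequality. After multiplication by $\chi^2$ we obtain $c_1m^2\leq C_1(1+m)$. Hence $m$ is bounded by a universal constant.
\end{proof}

Now that the Hessian has a sign up to a constant, the equation controls its horizontal part.

\begin{corollary}\label{weight}
Every admissible solution satisfies, in $B_{3/4}$ and with $C$ universal,
\[
|H|\leq C,\qquad|Xu_t|^2\leq C(1+|u_{tt}|),\qquad|D^2u|\leq C(1+|u_{tt}|).
\]
\end{corollary}

\begin{proof}
The matrix $H$ is bounded above, $\tr(gH)>0$, and $g$ is uniformly positive definite. So $H$ is bounded. The second estimate is the Cauchy--Schwarz inequality for the nonnegative form $CI-D^2u$ and the vectors $X_j$, $\p_t$. These vectors form a basis, which gives the third estimate.
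\end{proof}

\section{Higher order estimates}\label{shigher}

We state the next result for \eqref{gen}, because it will be applied after a dilation.

\begin{theorem}\label{higher}
Let $u$ be a smooth solution of \eqref{gen} in a ball $B$, with
\[
|u|+|Du|+|D^2u|\leq M,\qquad g\geq M^{-1}I,\qquad b\geq M^{-1}.
\]
For every smaller concentric ball $B'$ and every $m\geq3$ we have $|D^mu|\leq C$ in $B'$. The constant depends only on $n$, $m$, $M$, the radii, and bounds along the solution for the derivatives of $g$ and $b$ up to order $m$.
\end{theorem}

\begin{proof}
We argue by induction, shrinking the ball each time. Let $m\geq2$, assume that the derivatives of $u$ up to order $m$ are bounded, and put $f=D^mu$. We bound $Df$. Write
\[
A=|Xf|,\qquad A'=|XXf|,\qquad E=|Df|,\qquad E'=|XDf| .
\]
By \eqref{bracket}, $|f_t|\leq CA'$, and hence
\begin{equation}\label{horm}
E\leq C(A+A').
\end{equation}

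For a constant vector $V$ and any function $w$,
\begin{equation}\label{comm}
\begin{split}
\cL Vw-V\cL w={}&-2\sum_\alpha D^2w(Y_\alpha,VY_\alpha)-(V\theta)\cdot Yw\\
&-\sum_\alpha\theta_\alpha(VY_\alpha)\cdot Dw+(Vb_q)\cdot Dw,
\end{split}
\end{equation}
where $V$ acts on the coefficients of $Y_\alpha$. For $V=X_i$ the same formula holds with the additional terms $w_t\,\cL a_i+2\,Ya_i\cdot Yw_t$, and $\cL a_i$ is bounded by \eqref{lin}.

Let $\star$ denote any smooth function of $x,u,\dots,D^mu$. We claim that
\[
\cL f=\star\,Xf+\star .
\]
For $m=2$ this follows from \eqref{lin} and \eqref{comm}, because $\theta$ is linear in $XDu$. For larger $m$ it follows by differentiating and using \eqref{comm} again. Since $|X\star|\leq C(1+A)$ and $|D\star|\leq C(1+E)$, and $\theta$ is one of the functions $\star$, we obtain
\[
\begin{split}
|\cL f|&\leq C(1+A),\\
|\cL Xf|&\leq C(1+A^2+E+A'+E'),\\
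|\cL Df|&\leq C\big(1+E'+(1+A)E\big).
\end{split}
\]

Let $\zeta_0$ be a cutoff function with $0\leq\zeta_0\leq1$, equal to $1$ on the smaller ball. Put $\zeta=\kappa\zeta_0$, where $\kappa$ is the largest number in $(0,1]$ such that $\zeta^2A\leq1$ everywhere. By \eqref{lin}, \eqref{horm} and Young's inequality, with constants independent of $\kappa$,
\[
\begin{split}
\cL(\zeta^4E^2)&\geq c\,\zeta^4E'^2-C(1+\zeta^2E^2),\\
\cL(\zeta^2A^2)&\geq c\,\zeta^2A'^2-C(1+A^2)-C\zeta^2AE',\\
\cL|f|^2&\geq cA^2-C .
\end{split}
\]
Let $P=\delta\zeta^4E^2+\zeta^2A^2+\Lambda|f|^2$. Choose first $\delta$ small and then $\Lambda$ large. Using \eqref{horm} once more, we get
\[
\cL P\geq c(\zeta^2E^2+A^2)-C .
\]
At a maximum point of $P$ over the support of $\zeta$, either $\zeta=0$ or $\cL P\leq0$. In both cases $P\leq C$. Thus $\zeta A+\zeta^2E\leq C_*$ everywhere.

If $\kappa<1$, then at some point $1=\zeta^2A\leq C_*\kappa$. So $\kappa$ is bounded below, and $E$ is bounded on the smaller ball.
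\end{proof}

\section{Liouville property and interior estimates}\label{sliouville}

It remains to bound $u_{tt}$ from below. The dilations of Lemma \ref{dil} with $h=\rho^2\to0$ lead to the model equation
\begin{equation}\label{model}
\tr H=b(U_t),\qquad b\in C^\infty(\R),\quad b>0 .
\end{equation}

We recall a theorem of Bony \cite[Th\'eor\`eme 2.1]{B}. Let $Z$ be a closed set and $W$ a locally Lipschitz vector field. Suppose that $W(x_1)\cdot(x_1-y)=0$ whenever a closed ball centered at $y$ meets $Z$ only at the boundary point $x_1$. Then every integral curve of $W$ that meets $Z$ is contained in $Z$.

\begin{proposition}[Liouville Property]\label{liou}
Let $U\in C^2(\R^{2n+1})$ solve \eqref{model}, with $U(0)=0$ and $D_zU(0)=0$. Assume that $U_t$ and $H$ are bounded, and that $U-M|z|^2$ is concave for some $M$. Then $t\mapsto U_t(0,t)$ is constant.
\end{proposition}

\begin{proof}
Given $z$, follow the integral curve of $\sum z_jX_j$ from the origin for a unit time. Along it $a$ has derivative $RHz$, so $|a|\leq C|z|$. The derivatives of $t$ and $U$ along it are $a\cdot z$ and $Ja\cdot z$. The curve therefore ends at a point $(z,t)$ with $|t|+|U|\leq C|z|^2$. As $U_t$ is bounded,
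\[
|U(z,t)|\leq C(|z|^2+|t|)\qquad\text{everywhere.}
\]

The functions $\rho^{-2}U(\rho z,\rho^2t)$ solve \eqref{model}, are locally bounded, and become concave after subtracting $M|z|^2$. Along a sequence $\rho\to\infty$ they converge locally uniformly to a viscosity solution $V$ of \eqref{model}, and $V-M|z|^2$ is concave.

Let $m_+$ and $m_-$ be the limits of the nonincreasing function $U_t(0,t)$ at $-\infty$ and $+\infty$. Suppose that $m_+>m_-$. Then
\begin{equation}\label{wedge}
V(0,t)=m_+t\quad(t\leq0),\qquad V(0,t)=m_-t\quad(t\geq0).
\end{equation}
A finite concave function has the same asymptotic slope on parallel rays. Hence $V(z,t)-m_+t$ is nonincreasing in $t$ for every $z$. A supporting plane at $(0,-1)$ gives $V\leq m_+t+p\cdot z+M|z|^2$ for some $p$. Therefore
\[
\Phi(z,t)=\lim_{s\to+\infty}\big(V(z,t-s)+m_+s\big)=m_+t+\varphi(z)
\]
is finite, and the limit is locally uniform by concavity. So $\Phi$ is a viscosity solution of \eqref{model}, and $\Delta\varphi=b(m_+)$ in the viscosity sense. In particular $\Phi$ is smooth. We have $V\leq\Phi$, and by \eqref{wedge} the closed set $Z=\{V=\Phi\}$ is not empty.

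Let $X_j$ and $\cL$ now be the vector fields and the linearized operator of $\Phi$. Suppose that a closed ball with center $y$ and radius $r$ meets $Z$ only at the boundary point $x_1$, and that $X_j(x_1)\cdot(x_1-y)\neq0$ for some $j$. For $\gamma$ large, the function
\[
\psi=e^{-\gamma|x-y|^2}-e^{-\gamma r^2}
\]
satisfies $\cL\psi>0$ on a small closed ball $O$ centered at $x_1$. For small $\delta>0$, $\Phi-\delta\psi$ is then a strict classical supersolution in $O$. The function $V-\Phi+\delta\psi$ is negative on $\p O$ and vanishes at $x_1$, so it has an interior maximum. This is impossible, because $V$ is a subsolution.

By Bony's theorem, $Z$ is invariant under the flows of all the $X_j$. By \eqref{bracket} and Chow's connectivity theorem, $Z=\R^{2n+1}$. This contradicts \eqref{wedge}.
\end{proof}

\begin{theorem}[Interior Estimates]\label{interior}
For every $m\geq2$ and every admissible solution,
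\[
\sup_{B_{1/2}}|D^mu|\leq C,
\]
where $C$ depends only on $n$, $m$, $L$ and $\|k\|_{C^m}$.
\end{theorem}

\begin{proof}
Let $d(x)=3/4-|x|$. By Corollary \ref{weight} and Theorem \ref{higher}, it is enough to find a universal bound for $d^2|u_{tt}|$ in $B_{3/4}$.

Suppose that there is none. Take admissible solutions $u_j$ for which the maximum of this quantity tends to infinity, and let $x_j$ be maximum points. Put $\rho_j=|\p_t^2u_j(x_j)|^{-1/2}$. Then $d(x_j)/\rho_j\to\infty$, and $|\p_t^2u_j|\leq4\rho_j^{-2}$ in the ball of radius $d(x_j)/2$ about $x_j$.

Let $\tilde u_j$ be given by Lemma \ref{dil} at $x_j$, with $\rho=\rho_j$ and $h=\rho_j^2$. By Corollary \ref{weight}, on every fixed ball and for large $j$, the quantities
\[
\p_t\tilde u_j,\qquad\tilde H,\qquad\tilde X\p_t\tilde u_j,\qquad\p_t^2\tilde u_j
\]
are bounded by a universal constant. By \eqref{da}, so are $\tilde X\tilde a$ and $\p_t\tilde a$. Hence $|D\tilde a|\leq C(1+|\tilde a|)$. Since $\tilde a(0)=0$, Gronwall's lemma bounds $\tilde a$ locally. So the $\tilde u_j$ are locally bounded in $C^2$, and by Theorem \ref{higher} also in $C^3$.

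A subsequence converges in $C^2_{\rm loc}$ to an entire solution $U$ of \eqref{model}, with $b(s)=\kappa\sqrt{1+s^2}$ for some $\kappa>0$. Theorem \ref{semi} gives
\[
D^2\tilde u_j(e,e)\leq C\big(|e_z|^2+\rho_j^2e_t^2\big),
\]
so $U-C|z|^2$ is concave. The other hypotheses of Proposition \ref{liou} also pass to the limit, and thus $U_{tt}(0)=0$. But $|U_{tt}(0)|=1$ by the choice of $\rho_j$.
\end{proof}

\section{Viscosity solutions}\label{sviscosity}

Let $\Sigma(q)$ be the matrix with columns $Y_\alpha$, and write \eqref{levi} as $F(x,u,Du,D^2u)=0$, where
\[
F(x,s,q,S)=\tr\big(\Sigma(q)^TS\,\Sigma(q)\big)-k(x,s)\sqrt{1+|q|^2}.
\]
In the next two statements $k$ is smooth on $\overline B_1\times[-1,1]$.

\begin{lemma}[Comparison in Small Balls]\label{comp}
Given $L\ge1$, the following holds for all sufficiently small $\rho$. Let $u,v:\overline B_\rho\to[-1,1]$ be $L$-Lipschitz, with $v=u$ on $\p B_\rho$. If $v$ is a subsolution and $u$ is a supersolution in the set $\{v>u\}$, then $v\leq u$.
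\end{lemma}

\begin{proof}
Suppose that $m=\max(v-u)>0$, and note that $m\leq2L\rho$. Let $\tau=m/(8L^2)$. Let $(x,y)$, with $x=(z,t)$, maximize
\[
v(x)-u(y)-\frac{|x-y|^2}{2\tau}+\frac m\rho|z|^2 .
\]
Comparison with $(x,x)$ gives $|x-y|\leq2L\tau$, so $L|x-y|\leq m/4$. Also $v(x)-u(y)\geq m(1-\rho)\geq m/2$. Therefore $x$ and $y$ are interior points at which $v>u$.

Put $q=(x-y)/\tau$ and $q'=q-2m\rho^{-1}(z,0)$. Then $|q|\leq2L$ and $|q-q'|\leq2m$. Let $I_z$ be the projection on the $z$ variables. The theorem on sums \cite[Theorem 3.2]{CIL} gives symmetric matrices $S$, $S'$ such that
\[
S'(\xi',\xi')-S(\xi,\xi)\leq3|\xi-\xi'|^2/\tau\qquad\text{for all }\xi,\xi',
\]
and
\[
F\big(x,v(x),q',S'-2m\rho^{-1}I_z\big)\geq0\geq F\big(y,u(y),q,S\big).
\]
Subtracting, we find
\[
\frac{2m}\rho\tr g\leq\frac3\tau|\Sigma(q')-\Sigma(q)|^2+C\big(|x-y|+|v(x)-u(y)|+|q-q'|\big)\leq Cm .
\]
The constants do not depend on $\rho$ or $m$, and $\tr g\geq c>0$. This is a contradiction for small $\rho$.
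\end{proof}

We now define an elliptic regularization to which Theorem \ref{interior} applies. For $0\leq\e\leq1$ let
\[
E_\e:\C^n\times\C\times\R\to\C^n\times\R,\qquad E_\e(z,\zeta,t)=(z,\ t+\e\,{\rm Re}\,\zeta).
\]
Mark with a hat the objects of dimension $n+1$. The function $v\circ E_\e$ solves \eqref{levi} in dimension $n+1$, with curvature $k(E_\e\,\cdot\,,s)$, exactly when
\begin{equation}\label{reg}
F_\e[v]:=\tr\big(\Sigma_\e(Dv)^TD^2v\,\Sigma_\e(Dv)\big)-k(x,v)\sqrt{1+|E_\e^TDv|^2}=0,
\end{equation}
where $\Sigma_\e(q)=E_\e\hat\Sigma(E_\e^Tq)$. These coefficients are smooth in $(\e,q)$, and $F_0=F$.

For $\e>0$ the equation \eqref{reg} is elliptic. Indeed, $E_\e\hat X_j=X_j$ for $j\leq2n$. The field belonging to ${\rm Re}\,\zeta$ is mapped to $(\e+\hat a_{2n+1})\p_t$, and \eqref{CR} gives $|\hat a_{2n+1}|\leq\e|q_t|/\sqrt{1+q_t^2}<\e$. So $\Sigma_\e$ has rank $2n+1$.

\begin{proposition}[Approximation]\label{approx}
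Let $u$ be an $L$-Lipschitz viscosity solution of \eqref{levi} near the origin, with $u(0)=0$. There are $\rho>0$, a sequence $\e\to0^+$, and smooth solutions $v_\e$ of \eqref{reg} in $B_{\rho/2}$, such that $|Dv_\e|\leq L+2$ and $v_\e\to u$ uniformly.
\end{proposition}

\begin{proof}
Replace $\Sigma_\e(q)$ by $\Sigma_\e(\pi(q))$, where $\pi$ is smooth and compactly supported, with $\pi(q)=q$ for $|q|\leq L+3$. Multiply the last term of \eqref{reg} by a cutoff function of $(v,Dv)$, equal to $1$ when $|v|\leq1/2$ and $|Dv|\leq L+3$, and supported in $|v|<1$. We keep the notation $F_\e$.

Let $\rho\leq1/4$ and $\omega=\rho^2-|x|^2$. Let $u_\e$ be a mollification of $u$, so that $|Du_\e|\leq L$ and $u_\e\to u$. Let $\gamma$ be smooth and nondecreasing, zero on $(-\infty,0]$, positive on $(0,\infty)$ and constant on $[1,\infty)$. For $\Lambda>0$ consider
\begin{equation}\label{pen}
\begin{cases}
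F_\e[v]=\Lambda\gamma(v-u_\e-\omega)-\Lambda\gamma(u_\e-\omega-v)&\text{in }B_\rho,\\
v=u_\e&\text{on }\p B_\rho .
\end{cases}
\end{equation}
This equation is uniformly elliptic. Its leading coefficients depend only on $Dv$ and are constant for large $|Dv|$. Its lower order term is smooth and bounded, together with its first derivatives. Under these conditions there is a solution $v=v_\e\in C^\infty(\overline B_\rho)$, see \cite[Chapter 15]{GT}.

\smallskip\noindent
I STEP. \emph{Barriers.}
Let $d=\kappa(1-e^{-\omega/\kappa})$, with $0<\kappa\leq\e$. Then $0\leq d\leq\min\{\kappa,\omega\}$, $|Dd|\leq|D\omega|\leq1/2$, and
\[
D^2d\leq-\kappa^{-1}e^{-\omega/\kappa}D\omega\otimes D\omega .
\]
Suppose that $v-(u_\e+\omega+d)$ has a positive maximum. At that point \eqref{pen} and the ellipticity give
\[
\Lambda\gamma(d)\leq C_\e-c_\e\,\kappa^{-1}e^{-\omega/\kappa}|D\omega|^2,
\]
with $C_\e,c_\e>0$ independent of $\kappa$ and $\Lambda$. For $\kappa$ small, this is impossible where $\omega\leq\kappa$. Where $\omega>\kappa$ we have $d\geq\kappa/2$, so it is impossible for $\Lambda$ large. Fix such $\kappa$ and $\Lambda$. The same argument works from below, and we obtain
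\begin{equation}\label{trap}
|v-u_\e|\leq\omega+d\quad\text{in }B_\rho,\qquad|Dv|\leq L+1\quad\text{on }\p B_\rho .
\end{equation}

\smallskip\noindent
II STEP. \emph{Gradient bound.}
Suppose that $G=|Dv|^2+|z|^2/\rho$ has an interior maximum at a point where $|Dv|\geq L+1$. There $Dv\cdot(Dv-Du_\e\pm D\omega)\geq0$. So the gradient of the right side of \eqref{pen} has a nonnegative scalar product with $Dv$.

Let $\cL_\e$ be the linearization of $F_\e$ without its zero order term, and let $\cD=|\Sigma_\e^TD^2v|$. The drift of $\cL_\e$ is bounded by $C(1+\cD)$, and $\tr(\Sigma_\e^TI_z\Sigma_\e)\geq c$. Differentiating \eqref{pen}, we find
\[
0\geq\cL_\e G\geq2\cD^2-C(1+\cD)+c/\rho ,
\]
with $c$, $C$ independent of $\e$, $\Lambda$ and $\rho$. This is false for small $\rho$. With \eqref{trap} we conclude that $|Dv|\leq L+2$. For small $\rho$ and $\e$ also $|v|\leq1/2$, so the truncations have no effect.

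\smallskip\noindent
III STEP. \emph{Convergence.}
Along a sequence, $v_\e$ converges uniformly to an $(L+2)$-Lipschitz function $v$ with $v=u$ on $\p B_\rho$. On compact subsets of $\{v>u\}$ the right side of \eqref{pen} is eventually nonnegative, so $v$ is a viscosity subsolution of \eqref{levi} in that set. In the same way $v$ is a supersolution in $\{v<u\}$. For small $\rho$, Lemma \ref{comp} gives $v=u$. Hence the right side of \eqref{pen} eventually vanishes in $B_{\rho/2}$.
\end{proof}

We can now prove the result announced in the Introduction.

\begin{theorem}[Smoothness]\label{main}
Let $n\geq1$, let $\mathcal O\subset\R^{2n+1}$ be open, and let $k\in C^\infty(\mathcal O\times\R)$ be nowhere zero. Then every locally Lipschitz viscosity solution of \eqref{levi} in $\mathcal O$ belongs to $C^\infty(\mathcal O)$.
\end{theorem}

\begin{proof}
The statement is local. Complex conjugation in $\C^{n+1}$ replaces $u(z,t)$ by $-u(\bar z,t)$ and changes the sign of $k$. After this, a translation and a Euclidean dilation, we may assume that $k$ is smooth and positive on $\overline B_1\times[-1,1]$, that $u(0)=0$, and that the point under study is the origin.

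Take $v_\e$ from Proposition \ref{approx}. The functions $v_\e\circ E_\e$ are smooth solutions of \eqref{levi} in dimension $n+1$, in the ball of radius $\rho/4$. Their gradients are uniformly bounded. Their curvatures are uniformly positive and uniformly bounded in every $C^m$. After a translation and a fixed Euclidean dilation they are admissible solutions, with $L$ independent of $\e$.

By Theorem \ref{interior}, all their derivatives are bounded near the origin, uniformly in $\e$. Restricting to $\zeta=0$ and letting $\e\to0$, we conclude that $u$ is smooth near the origin.
\end{proof}

\begin{remark}
The assumption $k\neq0$ cannot be dropped. For $k\equiv0$ every smooth function of $t$ alone solves \eqref{levi}. By uniform approximation, every Lipschitz function of $t$ alone is a viscosity solution.
\end{remark}

\end{document}
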